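# Discreteness and a Weyl law for real opers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof, Frenkel and Kazhdan conjectured that the opers with real monodromy on a compact Riemann surface form a discrete set. This was recently proved for $SL_n$. We prove it for every simple group, and more generally for opers with arbitrary regular singularities and monodromy in any real form. For opers without singularities we also count the real opers. They satisfy a Weyl law, and asymptotically, away from the discriminant of the Hitchin base, they correspond bijectively to Bohr–Sommerfeld points.

## 1. Introduction

### 1.1. Notation

Let $G$ be a connected complex simple group and $\sigma$ the conjugation of its split real form $G(\mathbb R)$. Let $T$ be a split maximal torus, with Lie algebra $\mathfrak t=\mathfrak t_{\mathbb R}\otimes\mathbb C$, Weyl group $W$ and compact part $T_c=\exp(\mathrm i\mathfrak t_{\mathbb R})$. Let $X$ be a compact connected Riemann surface of genus $g_X$, and $D\subset X$ a finite set with $X\setminus D=\mathbb H/\pi_1$ hyperbolic. Fix a lift of $\pi_1$ to $SL_2(\mathbb R)$.

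Choose a principal triple $(e,h,f)$ in $\mathfrak g$ and a basis $e_1,\dots,e_r$ of $\ker\operatorname{ad}e$ with $[h,e_k]=2(d_k-1)e_k$. The map $\kappa(c)=f+\sum c_ke_k$ takes regular values and induces an isomorphism $\mathbb C^r\cong\mathfrak t/W$ [Ko]. Up to twists by the centre, the $G$-opers with regular singularities on $D$ are the equations
$$dY=\kappa(q(z))\,Y\,dz,\qquad q\in\bigoplus_kH^0\big(X,K_X^{d_k}(d_kD)\big),\tag{1}$$
on $\mathbb H$ [BD]. They descend to $X\setminus D$ through a factor of automorphy that is independent of $q$ and has values in $\exp(\mathbb Ch)\exp(\mathbb Ce)$. Write $\rho[q]$ for the monodromy. The oper is *real* if $\rho[q]$ is conjugate to $\sigma\rho[q]$.

The opers with given residues form an affine space $q^0+\mathcal B$, where
$$\mathcal B=\bigoplus_kH^0\big(X,K_X^{d_k}((d_k-1)D)\big),\qquad N=\dim\mathcal B.$$
Put $t\cdot a=(t^{d_k}a_k)_k$ and $\|a\|=\max|a_k|^{1/d_k}$, using Hermitian norms on the summands.

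### 1.2. Previous results

In the analytic Langlands correspondence, real opers are expected to form the spectrum of the quantum Hitchin system [Te, EFK]. Conjecture 1.11(1) of [EFK] states that, for $D=\emptyset$, they form a discrete set. The following was known.

* Faltings [Fa] proved the conjecture in rank one. Wakabayashi [Wa] proved that real opers induced from $PSL_2$-opers are isolated, allowing punctures.
* Dimakis and Wentworth [DW] proved the conjecture, with transversality, for $SL_n$. This also covers $Sp_{2n}$, $SO_{2n+1}$ and $G_2$. They report that Etingof, Frenkel and Kazhdan have an independent proof of discreteness for $SL_n$.
* Tan [Ta] proved discreteness in rank one for arbitrary regular singularities, and with it Eremenko's conjecture [Er] that only finitely many such equations have unitary monodromy.
* In rank one, real opers are described by multicurves [Go], and Dumas [Du] determined the asymptotics of their Schwarzians. For general $G$, Gaiotto and Witten [GW, §5] discuss a WKB quantization condition on physical grounds. I know of no counting theorem in rank at least two.

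### 1.3. New results

Fix $q^0,q^1$ as in (1), and let $\overline{\mathcal B}$ be $\mathcal B$ with the conjugate complex structure. Let $\varphi_1,\dots,\varphi_m$ generate the ring of functions on $\operatorname{Hom}(\pi_1,G)/\!/G$. Define a holomorphic map on $\mathcal B\times\overline{\mathcal B}$ and its zero set by
$$F(a,b)=\big(\varphi_l(\rho[q^0+a])-\varphi_l(\sigma\rho[q^1+b])\big)_l,\qquad\mathcal Z=F^{-1}(0).$$
The *multiplicity* of $\mathsf p\in\mathcal Z$ is $\dim\mathcal O_{\mathsf p}/(F)$.

**Theorem A.** *Let $G,X,D,q^0,q^1$ be arbitrary.*

1. *$\mathcal Z$ is discrete. It has $O(t^{2N})$ points with $\|a\|\le t$, counted with multiplicity.*
2. *For any antiholomorphic involution $\sigma'$ of $G$, the opers in $q^0+\mathcal B$ whose monodromy $\rho$ is conjugate to $\sigma'\rho$ form a closed discrete set. In particular, Conjecture 1.11(1) of [EFK] holds for every $G$.*
3. *Only finitely many opers in $q^0+\mathcal B$ have relatively compact monodromy.*

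For the second theorem let $D=\emptyset$ and $q^0=q^1=0$, so that $2N=(2g_X-2)\dim G$. A point $a\in\mathcal B$ is a section of $(\mathfrak t\otimes K_X)/W$. Its preimage in $\mathfrak t\otimes K_X$ is the *cameral curve* $p:\tilde X_a\to X$, which carries a tautological $\mathfrak t$-valued one-form $\lambda_a$. Let $\mathcal B^\circ$ be the set of sections that meet the discriminant only at smooth points, and transversally. It is Zariski open, and it is nonempty by Bertini's theorem, since each $K_X^{d_k}$ is globally generated.

For $a\in\mathcal B^\circ$, let $\mathfrak t_a$ be the sheaf on $X$ of locally constant $W$-equivariant maps from $\tilde X_a$ to $\mathfrak t_{\mathbb R}$. Let $\mathcal T_a$ be the sheaf of such maps $\tau$ to $T_c$ that satisfy $\alpha(\tau(y))=1$ whenever the reflection $s_\alpha$ fixes $y$ (compare [DG]). Put
$$H=H^1(X,\mathfrak t_a)=H^1(\tilde X_a,\mathfrak t_{\mathbb R})^W,\qquad \Pi(a)=\operatorname{Im}[\lambda_a]\in H,$$
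$$\Gamma=\ker\big(\exp(2\pi\mathrm i\,\cdot):H\to H^1(X,\mathcal T_a)\big).$$
The pair $(H,\Gamma)$ is locally constant in $a$. We check in §4 that $\Gamma$ is a lattice and $\Pi$ is a local diffeomorphism. Let $\operatorname{vol}$ be the pullback under $\Pi$ of the Lebesgue measure giving $\Gamma$ covolume one, extended by zero to $\mathcal B$.

Call a real oper $a$ *good* if $(a,a)\in\mathcal Z$ has multiplicity one and $\rho[a]$ is conjugate into $G(\mathbb R)$.

**Theorem B.** *Let $D=\emptyset$.*

1. (Weyl law.) *If $\Omega\subset\mathcal B$ is bounded and $\partial\Omega$ has measure zero, then $\operatorname{vol}(\Omega)<\infty$ and*
$$\#\{\text{real opers in }t\cdot\Omega\}=\big(\operatorname{vol}(\Omega)+o(1)\big)\,(t/\pi)^{(2g_X-2)\dim G}.$$
*The same formula counts the good real opers in $t\cdot\Omega$. It also counts, with multiplicity, the points of $\mathcal Z$ with $a\in t\cdot\Omega$.*
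2. (Bohr–Sommerfeld rule.) *Every point of $\mathcal B^\circ$ has a neighbourhood $O$ with the following properties for large $t$. If $a\in O$ and $(t\cdot a,t\cdot b)\in\mathcal Z$, then $a=b$, the oper $t\cdot a$ is good, and*
$$t\,\Pi(a)=\gamma(a)+O(1/t)\quad\text{with }\gamma(a)\in\pi\Gamma.$$
*The map $a\mapsto\gamma(a)$ is injective. For each compact $Q\subset O$, its image contains $\pi\Gamma\cap t\,\Pi(Q)$ once $t$ is large.*

In particular, real opers are Zariski dense among opers. It is also conjectured in [EFK] that every real oper has monodromy in the split form. Theorem B proves this, and transversality, for a set of density one. We do not prove either statement for all real opers.

### 1.4. Method

Our method resembles a construction of Alim, Beck and Fredrickson [ABF]. They place an oper with a real structure in its $\hbar$-family and construct the gauge transformation to a frame adapted to the real structure. Its consistency becomes a system of equations for the coefficients of the oper. Their real structure comes from a variation of Hodge structure. We have no Hodge structure, so we construct the gauge transformation asymptotically as $\hbar=1/t\to0$. Its consistency equations are the Bohr–Sommerfeld conditions (§§5–7).

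This construction fails near the discriminant. There we use a rigidity theorem valid for arbitrarily degenerate spectral curves (§2) and a Monge–Ampère estimate (§3). Deducing discreteness from an asymptotically totally real analytic set is also the final step of [Ta].

## 2. Rigidity of WKB spectra

In this section $t_j\to\infty$. Limits and the symbol $o(\cdot)$ are taken along a fixed nonprincipal ultrafilter, so any choice from a finite set may be assumed independent of $j$.

**Lemma 2.1.** *Let $A_j\to A$ be holomorphic $n\times n$ matrices converging locally uniformly on a plane domain, and consider $y'=t_jA_jy$.*

*(a) Along a fixed compact path, the propagator and its inverse have norm at most $\exp\big(t_j\int\operatorname{sr}(A)|dz|+o(t_j)\big)$, where $\operatorname{sr}$ is the spectral radius.*

*(b) Suppose that near $z_0$ the eigenvalues $\lambda_i$ of $A$ are holomorphic, and any two are identical or distinct at $z_0$. Then there are solutions $y_{j,i}$ such that, for $z$ in a fixed neighbourhood of $z_0$ and uniformly in $c\in\mathbb C^n$,*
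$$\Big|\sum c_iy_{j,i}(z)\Big|=e^{o(t_j)}\max_i|c_i|\exp\Big(t_j\operatorname{Re}\int_{z_0}^z\lambda_i\,dz\Big).$$

*Proof.* (a) Near each point there is a constant norm in which $\|A\|<\operatorname{sr}(A)+\varepsilon$. Subdivide the path and apply Gronwall's inequality. The changes of norm cost a factor independent of $j$.

(b) Let $\Lambda$ be the semisimple part of $A(z_0)$. Take a square centred at $z_0$, oriented so that for each nonzero difference $\mu$ of eigenvalues of $\Lambda$, the function $\operatorname{Re}\mu z$ is maximal at a single vertex $v$. Then $\operatorname{Re}\mu(z-v)\le-c|z-v|$ on the square, with $c>0$ independent of its size. Integration from $v$ along segments gives a right inverse of $\partial-t\mu$ on bounded holomorphic functions, of norm at most $1/(ct)$.

After a constant change of basis and a shrinking of the square, $\Lambda$ is diagonal and $R_j=A_j-\Lambda$ is as small as we please. Let $\mathrm d$ and $\mathrm o$ denote block-diagonal and off-diagonal parts. The contraction principle gives a uniformly small off-diagonal solution of
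$$Q_j'=t_j\big([\Lambda,Q_j]+(R_j+R_jQ_j)^{\mathrm o}-Q_j(R_j+R_jQ_j)^{\mathrm d}\big).$$
The substitution $y=(1+Q_j)w$ gives $w'=t_jB_jw$ with $B_j=\Lambda+(R_j+R_jQ_j)^{\mathrm d}$. By Montel's theorem $Q_j\to Q$ and $Q_j'/t_j\to0$. Hence $B_j\to(1+Q)^{-1}A(1+Q)$. Each block of this limit has a single eigenvalue $\lambda_i(z)$. Apply (a) to the block minus $\lambda_i$. ∎

Let $\Sigma\subset X$ be finite and $U=X\setminus\Sigma$. A *spectrum* is an $n$-valued holomorphic one-form $\lambda=\{\lambda_1,\dots,\lambda_n\}$ on $U$, with repetitions allowed, such that $|\lambda_i|=O(|z|^{\varepsilon-1}|dz|)$ near $\Sigma$ for some $\varepsilon>0$.

Let $E_j$ be rank $n$ local systems on $U$, with a Hermitian norm on each fibre. No continuity of the norms is required. We say that $(E_j)$ *has spectrum $\lambda$* if each $x_0\in U$ has a disc neighbourhood with flat frames $(y_{j,i})_i$ such that, for each $x$ in the disc and uniformly in $c$,
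$$\Big\|\sum c_iy_{j,i}\Big\|_x=e^{o(t_j)}\max_i|c_i|\exp\Big(t_j\operatorname{Re}\int_{x_0}^x\lambda_i\Big).\tag{2}$$
Duals, tensor products and exterior powers inherit this property, with the induced frames and spectra. The complex conjugate of $(E_j)$ has the same spectrum as $(E_j)$. An index $i$ is *dominant* for $s_j=\sum c_{j,l}y_{j,l}$ if $|c_{j,i}|=e^{o(t_j)}\max_l|c_{j,l}|$.

**Lemma 2.2.** *Suppose that $s_j$ generates, near $x_0$, a rank one local subsystem of $E_j$ defined on all of $U$. Let $i$ be dominant. Then, for $x$ near $x_0$,*
$$\|s_j\|_x=e^{o(t_j)}|c_{j,i}|\exp\Big(t_j\operatorname{Re}\int_{x_0}^x\lambda_i\Big).$$
*If $s_j$ is single-valued on $U$, then $\lambda_i=0$.*

*Proof.* On the universal cover put $u(x)=\lim t_j^{-1}\log(\|s_j\|_x/\|s_j\|_{x_0})$. By (2), locally $u=\max_l(m_l+\operatorname{Re}\int\lambda_l)$ with constants $m_l\in[-\infty,\infty]$. By connectedness $u$ is finite everywhere. It is subharmonic and locally Lipschitz, with $|du|\le\max|\lambda_l|$.

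Deck transformations change $u$ by constants, so $du$ and the positive measure $\Delta u$ descend to $U$. Let $\chi_\delta$ be standard cutoffs vanishing within distance $\delta$ of $\Sigma$. Then
$$\int\chi_\delta\,\Delta u=-\int\langle d\chi_\delta,du\rangle=O(\delta^\varepsilon).$$
So $u$ is harmonic. Dominance gives $u\ge\operatorname{Re}\int_{x_0}^x\lambda_i$ near $x_0$, with equality at $x_0$. The minimum principle forces equality, which is the first claim.

If $s_j$ is single-valued, then $u$ is a bounded harmonic function on $U$. It is therefore constant, and $\lambda_i=0$. ∎

**Proposition 2.3.** *If $(E_j)$ and $(E'_j)$ have spectra $\lambda$ and $\lambda'$ and isomorphic semisimplifications, then $\lambda=\lambda'$.*

*Proof.* We first show that if $L_j\subset E_j$ are local subsystems, then $L_j\oplus E_j/L_j$, with the induced norms, has spectrum $\lambda$. Near $x_0$, let $I$ index the largest Plücker coordinate of $L_j$ in the frame (2). Then $L_j$ is the graph of a map from the span of the $y_{j,i}$ with $i\in I$ to the span of the remaining vectors.

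The entries of this map are ratios of Plücker coordinates. By Lemma 2.2 for $\det L_j$, they are at most $e^{o(t_j)}$ in the frame $y_{j,i}\exp(-t_j\operatorname{Re}\int_{x_0}^x\lambda_i)$, for each $x$ near $x_0$. Thus the flat identifications of $L_j$ and $E_j/L_j$ with the two spans distort norms by $e^{o(t_j)}$, as claimed.

Repeating this step, we may assume that there are isomorphisms $\Psi_j:E_j\to E_j'$. Perform Gaussian elimination with complete pivoting on the matrix of $\Psi_j$ in the frames (2). After reordering both frames,
$$\Psi_j=\mathsf L\operatorname{diag}(\delta_1,\dots,\delta_n)\,\mathsf U,$$
where $\mathsf L$ and $\mathsf U$ are lower and upper unitriangular with entries bounded by $1$, and $|\delta_{k+1}|\le2|\delta_k|$. Every $k\times k$ minor is then bounded by a constant times the leading minor $\delta_1\cdots\delta_k$.

So the leading minor is a dominant coordinate of the single-valued flat section $\wedge^k\Psi_j$ of $\operatorname{Hom}(\wedge^kE_j,\wedge^kE_j')$. Lemma 2.2 gives $\sum_{i\le k}(\lambda_i'-\lambda_i)=0$ for every $k$. ∎

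We now apply this to opers. For $q=t\cdot a$, the constant gauge transformation $t^{-h/2}$ turns (1) into
$$dY=t\,\kappa(a)\,Y\,dz.\tag{3}$$
The factor of automorphy becomes $J=J_0\exp(t^{-1}\phi\,e)$, where $J_0\in\exp(\mathbb Ch)$ and the function $\phi$ do not depend on $t$. Put $F_t(a,b)=F(t\cdot a,t\cdot b)$.

**Proposition 2.4.** *For each compact $\mathcal K\subset\mathcal B\times\overline{\mathcal B}$ there is a constant $C$ with the following properties. First, $|F_t|\le e^{Ct}$ on $\mathcal K$ for $t\ge1$. Second, if $(a_j,b_j)\to(a,b)$ in $\mathcal K$ and $|F_{t_j}(a_j,b_j)|\le e^{-Ct_j}$, then $a=b$.*

*Proof.* Let $\Delta\subset\mathbb H$ be a strict fundamental domain whose closure is a finite-sided convex polygon. Use as generators of $\pi_1$ the finitely many $\gamma$ with $\gamma\overline\Delta\cap\overline\Delta\ne\emptyset$.

Let $Y_j$ solve (3) with $t=t_j$ and coefficient $a_j+t_j^{-1}\cdot q^0$, and let it equal $1$ at a base point. Its monodromy $\rho_j$ satisfies $Y_j(\gamma x)\rho_j(\gamma)=J(\gamma,x)Y_j(x)$. Define $\tilde\rho_j$ in the same way from $b_j$ and $q^1$. By Gronwall's inequality, both representations are bounded by $e^{C_0t_j}$ on the generators, with $C_0$ independent of the sequence in $\mathcal K$. This proves the first assertion.

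For a real polynomial $P$ with nonempty zero set $\mathcal N$, there are $c,k,l>0$ such that $|P(x)|\ge c(1+|x|)^{-k}\operatorname{dist}(x,\mathcal N)^l$ [Hö]. Apply this to the equations defining pairs of representations with the same image in the character variety. Given $C_1$, we can then choose $C$ so that there is such a pair $(\rho'_j,\sigma\tilde\rho_j')$ with $\rho_j'$ and $\tilde\rho_j'$ within $e^{-C_1t_j}$ of $\rho_j$ and $\tilde\rho_j$ on the generators.

Let $V$ belong to a finite set of representations generating the representation ring of $G$. The eigenvalues of $\kappa(a)dz$ on $V$ are $O(\max|a_k|^{1/d_k})$ pointwise. They therefore form a spectrum $\lambda_a^V$, once $\Sigma$ contains $D$ and the points where distinct eigenvalues meet. These eigenvalues are integrable along paths into the cusps. Lemma 2.1(a) thus gives $|Y_j(x)^{\pm1}|\le e^{C_2t_j+o(t_j)}$ for each $x\in\Delta$, with $C_2$ independent of $x$ and of the sequence in $\mathcal K$.

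For a representation $\rho$, put norms on the local system $V\circ\rho$ by
$$\|v\|_{\gamma x}=|Y_j(x)\rho(\gamma)^{-1}v|\qquad(x\in\Delta).$$
For $\rho=\rho_j$ this is comparable to $|Y_j(\gamma x)v|$. By Lemma 2.1(b), $V\circ\rho_j$ has spectrum $\lambda_a^V$. Near $\Delta$ only the generators occur in this formula. If $C_1$ is large in terms of $C_0$ and $C_2$, replacing $\rho_j$ by $\rho_j'$ changes the norms there by factors tending to $1$. So $V\circ\rho_j'$ has spectrum $\lambda_a^V$.

Likewise $V\circ\tilde\rho_j'$ has spectrum $\lambda_b^V$. So does $V\circ\sigma\tilde\rho_j'$, which is its complex conjugate because $V$ is defined over $\mathbb R$. Proposition 2.3 gives $\lambda_a^V=\lambda_b^V$.

Finally, suppose $x,y\in\mathfrak t$ have the same eigenvalues in all these $V$. Then $e^{sx}\in We^{sy}$ for all $s$, so $x\in Wy$. Hence $a=b$. ∎

## 3. Proof of Theorem A

### 3.1. Discreteness

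Suppose $(a_j,b_j)\in\mathcal Z$ tends to infinity, and put $t_j=\max(\|a_j\|,\|b_j\|)$. By Proposition 2.4, every limit of $t_j^{-1}\cdot(a_j,b_j)$ is a nonzero point of the diagonal. In particular,
$$\|b\|\le2\|a\|+O(1)\quad\text{on }\mathcal Z.\tag{4}$$

Let $d=\prod d_k$. The polynomial $P(a,b)=\sum_k\langle a_k,b_k\rangle^{d/d_k}$ is holomorphic on $\mathcal B\times\overline{\mathcal B}$. It is homogeneous for our scaling and positive at nonzero points of the diagonal. Therefore $e^{-P}\to0$ at infinity on $\mathcal Z$.

On each irreducible component of $\mathcal Z$, the function $|e^{-P}|$ attains its maximum, so $P$ is constant there. The component is then compact, hence a point.

### 3.2. Counting

Put $n=2N$. Choose linear coordinates $x+\mathrm iy$ on $\mathcal B\times\overline{\mathcal B}\cong\mathbb C^n$ in which the diagonal is $\mathbb R^n$. Define
$$\mu_t=t^{-n}\sum_{\mathsf p\in\mathcal Z}\operatorname{mult}(\mathsf p)\,\delta_{t^{-1}\cdot\mathsf p}.$$

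We use two results of pluripotential theory, with $dd^c=\frac{\mathrm i}\pi\partial\bar\partial$.

* If $v$ is plurisubharmonic on a ball $\mathbb B$ and $|v|\le C$, then $\int_O(dd^cv)^n\le(2C)^n\operatorname{cap}(O,\mathbb B)$. The capacity is finite for $O\Subset\mathbb B$, and a compact pluripolar set has neighbourhoods of arbitrarily small capacity [BT].
* If a holomorphic map $F$ has isolated zeros, then $(dd^c\max(\log|F|,-R))^n$ converges weakly as $R\to\infty$. The mass of the limit at a zero is the Hilbert–Samuel multiplicity of $(F)$ [De]. This is at least $\dim\mathcal O/(F)$.

**Proposition 3.1.** *The measures $\mu_t$ are locally bounded as $t\to\infty$. Every weak limit is carried by $\mathbb R^n$ and gives no mass to compact pluripolar sets.*

*Proof.* Fix a ball $\mathbb B$, and let $C$ be given by Proposition 2.4 for $\overline{\mathbb B}$. Put $u_t=t^{-1}\log|F_t|$. Then $u_t\le C$ on $\mathbb B$. For each $\varepsilon>0$ and large $t$, we also have $u_t>-C$ on $\mathbb B\cap\{|y|\ge\varepsilon\}$. This proves the claim about the support.

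Let $L\subset\mathbb R^n$ be compact, with an open neighbourhood $O\Subset\mathbb B$. Choose three smooth functions:

* $\phi:\mathbb R^n\to[-1,1]$, equal to $1$ on $L$ and to $-1$ outside a compact subset of $O\cap\mathbb R^n$;
* $\psi:\mathbb R\to\mathbb R$, convex and nondecreasing, zero on $(-\infty,0]$, with $\psi(1)=1$;
* $\eta:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$.

For large $A$, the function
$$\chi=\eta(A|y|^2)\,\psi\big(\phi(x)+A|y|^2\big)$$
is compactly supported in $O$ and plurisubharmonic near $\mathbb R^n$. It equals $1$ on $L$ and satisfies $0\le\chi\le\psi(2)$.

Put $v=\max(u_t,-C)$ and $w=\max(u_t,-R)$ with $R>C$. For large $t$, the function $w-v\le0$ vanishes outside the region where $dd^c\chi\ge0$. Hence
$$\int\chi\,\big[(dd^cw)^n-(dd^cv)^n\big]=\int(w-v)\,dd^c\chi\wedge\sum_{k=0}^{n-1}(dd^cw)^k\wedge(dd^cv)^{n-1-k}\le0.$$
Letting $R\to\infty$ gives $\int\chi\,d\mu_t\le\psi(2)(2C)^n\operatorname{cap}(O,\mathbb B)$. The remaining claims follow. ∎

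Together with (4), this proves Theorem A(1).

### 3.3. Real forms

Principal triples are conjugate, so up to an inner automorphism $\sigma\sigma'$ is an automorphism $\delta$ fixing $(e,h,f)$. It acts linearly on the $e_k$, preserving degrees, and $\delta\rho[q]=\rho[\delta q]$. If $\rho[q^0+a]$ is conjugate to its image under $\sigma'$, then $(a,\delta a)\in\mathcal Z$ for $q^1=\delta q^0$. This proves (2).

For (3), it remains to show that the opers with relatively compact monodromy form a bounded set. Otherwise take such opers $q^0+t_j\cdot a_j$ with $t_j\to\infty$ and $a_j\to a\neq0$. In a faithful representation $V$, their local systems have spectrum $\lambda_a^V$ for the norms used above. They have spectrum $0$ for invariant Hermitian norms. Proposition 2.3 gives $a=0$, a contradiction. ∎

## 4. Cameral curves

From now on $D=\emptyset$. For $a\in\mathcal B^\circ$, the curve $\tilde X_a$ is smooth, and each ramification point is fixed by exactly one reflection. For $\dot a\in\mathcal B$, let $\dot\lambda(\dot a)$ be the derivative of $\lambda_a$ in the direction $\dot a$, taken over a fixed point of $X$.

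**Lemma 4.1.**

*(a) $\tilde X_a$ is connected. If $\omega\neq0$ is a $W$-equivariant $\mathfrak t$-valued holomorphic one-form and $0\ne\nu\in\mathfrak t^*$, then $\nu(\omega)$ vanishes on no open set.*

*(b) $H^0(X,\mathfrak t_a)=0$, and $H^0(X,\mathcal T_a)$ is the centre $Z(G)$.*

*(c) The map $\dot a\mapsto\dot\lambda(\dot a)$ is an isomorphism from $\mathcal B$ onto the space of equivariant holomorphic one-forms. Hence $\Pi$ is a local diffeomorphism.*

*Proof.* (a) The ring $\mathbb C[\mathfrak t]$ is graded free over its invariants. So $p_*\mathcal O$ is the sum of $\mathcal O_X$ and negative powers of $K_X$, and $h^0(\mathcal O_{\tilde X_a})=1$. If $\nu(\omega)$ vanishes on an open set, then $(w\nu)(\omega)=0$ everywhere for all $w\in W$. But $W\nu$ spans $\mathfrak t^*$.

(b) Global sections are constant by (a). Every root $\alpha(\lambda_a)$ is a section of $p^*K_X$, so it has a zero, which is a fixed point of $s_\alpha$. Thus a global section is killed by all roots.

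(c) Near a fixed point of $s_\alpha$, write $\lambda_a=(\mu+\sqrt w\,\alpha^\vee)dz$ with $\alpha(\mu)=0$. Here $(\mu,w)$ are local coordinates on $\mathfrak t/W$, and $\sqrt w$ is a coordinate on $\tilde X_a$. Then
$$\dot\lambda=\Big(\dot\mu+\frac{\dot w}{2\sqrt w}\,\alpha^\vee\Big)dz,$$
which is the general equivariant holomorphic form there. Elsewhere $\mathfrak t\to\mathfrak t/W$ is a local isomorphism. So $\dot a\mapsto\dot\lambda$ is an isomorphism of sheaves. The map $d\Pi=\operatorname{Im}[\dot\lambda]$ is bijective by the Hodge decomposition. ∎

Fix $a_0\in\mathcal B^\circ$. Choose finitely many pairs of small concentric hyperbolic discs $U_i\Subset U_i^+$ such that the $U_i$ cover $X$. Arrange that each branch point of $a_0$ is the centre of one pair and lies outside the closures of all the other discs. Call these pairs *turning*, and take their closures to be disjoint. Call the others *regular*.

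Let $X'$ be the complement of the turning discs $U_i$. Then $p^{-1}(X')$ is $\tilde X_a$ with finitely many disjoint discs removed. It is connected and carries all of $H_1(\tilde X_a)$. We let $a$ vary in a small neighbourhood $O_1$ of $a_0$, on which $\Pi$ is a diffeomorphism.

Both sheaves have vanishing $H^1$ on each $U_i$, so the cover $(U_i)$ computes their $H^1$ on $X$. The Čech complex of $\mathcal T_a$ consists of compact abelian Lie groups and is independent of $a\in O_1$. Its complex of Lie algebras is the Čech complex of $\mathrm i\mathfrak t_a$. Therefore $\Gamma$ is a lattice, and $H/\Gamma$ is the identity component of $H^1(X,\mathcal T_a)$.

## 5. Local real structures

Write $\nabla_a$ for the connection (3). We construct approximate isomorphisms $\nabla_a\to\sigma\nabla_a$ on each disc, and compute the obstruction to gluing them.

### 5.1. Normal forms

Let $\theta$ be the Chevalley involution, which commutes with $\sigma$ and inverts $T$. Put $K=G^\theta$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the eigenspace decomposition. Each root $\alpha$ has a homomorphism $\iota:SL_2\to G$ that intertwines complex conjugation with $\sigma$ and inverse transpose with $\theta$.

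The finite group $\hat W=N_K(\mathfrak t)$ is generated by the $2$-torsion of $T$ and the elements $\iota\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. It surjects onto $W$ and is fixed pointwise by $\sigma$.

Every semisimple element of $\mathfrak p$ is $K$-conjugate into $\mathfrak t$ [KR]. After conjugating the principal triple, we may assume that $h\in\mathfrak k$ and $f,e_1,\dots,e_r\in\mathfrak p$ [Hi, §6]. Then $\kappa(a)\in\mathfrak p$ and $J_0\in K$.

Put $n_\pm=\frac12\left(\begin{smallmatrix}1&\pm\mathrm i\\\pm\mathrm i&-1\end{smallmatrix}\right)$. We regard these nilpotent matrices as elements of $\mathfrak p$ through $\iota$. The next lemma is the classical formal reduction at a simple turning point [Ws], refined so that its leading term lies in $K$.

**Lemma 5.1.** *If the discs and $O_1$ are small, then near each $\overline{U_i^+}$ there is a formal gauge transformation*
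$$g=g_0\exp\Big(\sum_{m\ge1}t^{-m}x_m\Big),\qquad g_0\in K,$$
*such that $Y=gy$ turns (3) into $dy=t\omega y$, where:*

* *on a regular disc, $\omega=dS$ is a branch of $\lambda_a$;*
* *on a turning disc, $\omega=dS+(n_-+\zeta n_+)d\zeta$ for some root $\alpha$. Here $S=S_0+O(t^{-2})$ is $\mathfrak t$-valued with $\alpha(S)=0$, and $\zeta=\zeta_0+O(t^{-2})$, where $\zeta_0$ is a coordinate vanishing at the branch point.*

*All coefficients are holomorphic in $(z,a)$.*

*Proof.* Let $x$ be the value of $\kappa(a_0)$ at the centre of the disc. Conjugate by $K$ so that its semisimple part lies in $\mathfrak t$, and let $\mathfrak l$ be the centralizer of that part. Thus $\mathfrak l=\mathfrak t$ or $\mathfrak l=\mathfrak t+\iota(\mathfrak{sl}_2)$. Since $\operatorname{ad}x$ is invertible on $\mathfrak l^\perp$ and exchanges $\mathfrak k$ with $\mathfrak p$, the map $K\times(\mathfrak l\cap\mathfrak p)\to\mathfrak p$ is a submersion at $(1,x)$. Hence a holomorphic $g_0\in K$ conjugates $\kappa(a)$ into $\mathfrak l\cap\mathfrak p$.

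In the turning case the $\mathfrak{sl}_2$-part is $un_-+vn_+$, where $uv$ has a simple zero. Precomposing $\iota$ with conjugation by $\operatorname{diag}(1,-1)$ exchanges $n_\pm$, so we may assume that $u$ does not vanish. Solve $\zeta_0\zeta_0'^2=uv$ with $\zeta_0$ vanishing at that zero. Then use $\iota(SO_2)$ to arrange $u=\zeta_0'$. This gives the leading term $\omega_0$.

Suppose the normal form holds up to an error $t^{-m}R+O(t^{-m-1})$ in $\omega$. A gauge transformation $\exp(t^{-m}x_m)$ removes the part of $R$ in the image of $\operatorname{ad}\omega_0$. For $m=1$ this is all of $R$: we have $R=-g_0^{-1}dg_0\in\mathfrak k$, and $\mathfrak k\cap\mathfrak l$ is $0$ or $\mathbb C[n_-,n_+]$.

Let $m\ge2$. In the regular case the remaining error lies in $\mathfrak t$, and the gauge transformation $\exp(t^{1-m}\int R)$ removes it. In the turning case it is a central term of $\mathfrak l$, which we absorb in $S$, plus a multiple of $n_+$. Replacing $\zeta$ by $\zeta+t^{-m}\eta$ changes $\omega$, modulo the image of $\operatorname{ad}\omega_0$ and higher orders, by
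$$t^{-m}(2\zeta_0\,d\eta+\eta\,d\zeta_0)\,n_+.$$
The operator $2\zeta_0\partial_{\zeta_0}+1$ is bijective on holomorphic functions on the disc. This completes the induction. ∎

### 5.2. The Airy equation

Put $v_\pm=(1,\pm\mathrm i)^{\mathsf T}$ and $\mathsf j=e^{2\pi\mathrm i/3}$. We have $n_\mp v_\pm=v_\mp$ and $n_\pm v_\pm=0$. So the equation $y'=t(n_-+\zeta n_+)y$ has the solutions
$$y_k=\phi_kv_-+t^{-1}\phi_k'v_+,\qquad\phi_k=\mathrm i\sqrt\pi\,t^{1/6}\,\mathsf j^k\operatorname{Ai}(\mathsf j^kt^{2/3}\zeta),\qquad k\in\mathbb Z/3.$$
The standard connection and Wronskian formulas [Ol] give $y_0+y_1+y_2=0$ and $\det(y_{k-1},y_k)=1$.

Let $\xi_k=\frac23(\mathsf j^k\zeta)^{3/2}$, using the principal branch. For $|\arg\mathsf j^k\zeta|<\pi$, the expansion
$$\operatorname{Ai}(x)\sim\tfrac1{2\sqrt\pi}\,x^{-1/4}e^{-\frac23x^{3/2}}(1+\cdots)$$
shows that $u_k=y_ke^{t\xi_k}$ has an asymptotic expansion in $1/t$. Up to sign, this expansion depends only on the branch $\xi_k$. Its leading term is an eigenvector of the symmetric matrix $n_-+\zeta n_+$, and
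$$u_k^{\mathsf T}u_k=4t^{-1}\phi_k\phi_k'\,e^{2t\xi_k}\longrightarrow1.$$

Put $\mathbf A=(y_0,y_1)$. Given $\zeta$, choose $k$ with $\arg\mathsf j^k\zeta\in[0,2\pi/3]$. Then $\xi_{k-1}=-\xi_k$, and
$$\mathbf A\,\mathsf r=(u_{k-1},u_k)\operatorname{diag}(e^{t\xi_k},e^{-t\xi_k})\quad\text{for some }\mathsf r\in SL_2(\mathbb Z).\tag{5}$$
For $\zeta\ne0$ the leading term of $(u_{k-1},u_k)$ lies in $SO_2$, since its columns are orthonormal. Uniformly on bounded parts of the sector, $u_{k-1}$ and $u_k$ are $O(t^{1/6})$. As $\mathsf r$ is real, it follows that
$$\overline{\mathbf A}\mathbf A^{-1}=O(t^{1/3})\quad\text{on bounded sets.}\tag{6}$$

### 5.3. The obstruction cocycle

Away from branch points, a *WKB frame* is a formal solution $\hat g\,e^{t\Phi}$ of (3), where $\Phi$ is a primitive of a branch of $\lambda_a$ and $\hat g$ is a series in $1/t$ with leading term in $K$. The factor of automorphy preserves this notion, and $\hat W$ acts on such frames on the right.

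Two WKB frames differ by a right factor $n\exp(tc)$, with $n\in\hat W$ and with $c\in\mathfrak t[[1/t]]$ constant and having no term in $1/t$. Indeed, their leading terms differ by a unique $n\in\hat W$. After removing $n$, the phases differ by a constant. The logarithm $x=O(1/t)$ of the ratio of the amplitudes satisfies $dx=t[\lambda_a,x]$. Its root components therefore vanish order by order, and its $\mathfrak t$-component is constant.

Lemma 5.1 and (5) give each disc a distinguished $\hat W$-orbit of WKB frames near each non-branch point. Their phases form an equivariant primitive $\Phi_i$ of $\lambda_a$ on $p^{-1}(U_i^+)$. On an overlap, match the frames of the two discs so that $n=1$. Then
$$\hat g_ke^{t\Phi_k}=\hat g_ie^{t\Phi_i}\exp(t\,c_{ik}),\qquad c_{ik}=\Phi_k-\Phi_i+O(t^{-2}).$$
A frame determines a sheet of $\tilde X_a$. So $(c_{ik})$ is a Čech cocycle with values in $\mathfrak t_a\otimes\mathbb C[[1/t]]$. It is holomorphic in $a$, and its leading term represents $[\lambda_a]$.

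### 5.4. Truncation

Fix a large integer $M$, and truncate the series $\sum t^{-m}x_m$, $S$, $\zeta$ and $c_{ik}$ after the term $t^{-M}$. Call a quantity **tame** if it is $O(t^C)$, and **negligible** if it is $O(t^{C-M})$. In both cases the exponent $C$ must be independent of $M$, while the implied constant may depend on $M$. Only finitely many exponents $C$ occur below, and $M$ is taken large compared with all of them.

Put
$$\Pi_t(a)=\operatorname{Im}[c]\in H,\qquad\epsilon_{ik}=\exp(-2\mathrm it\operatorname{Im}c_{ik}).$$
Then $\Pi_t=\Pi+O(t^{-2})$ in $C^1$. The $\mathcal T_a$-valued cocycle $\epsilon$ is a coboundary exactly when $t\,\Pi_t(a)\in\pi\Gamma$.

Let $\mathfrak l_i$ be the algebra $\mathfrak l$ from Lemma 5.1, and $Z_i$ its centralizer in $G$. Thus $Z_i$ is $T$ or $\ker\alpha\subset T$, and $Z_i\cap T_c=\mathcal T_a(U_i)$. Put $Y_i=g_ie^{tS_i}$ on regular discs and $Y_i=g_ie^{tS_i}\iota(\mathbf A(\zeta_i))$ on turning discs. For $\tau\in Z_i$ define
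$$\Psi_i(\tau)=\sigma(Y_i)\,\tau\,Y_i^{-1}=\Psi_i(1)\,g_i\tau g_i^{-1}.$$

**Lemma 5.2.** *Let $\tau,\tau_i,\tau_k$ range over compact sets. The following tame and negligible bounds hold together with derivatives of order at most four.*

*(a) $\Psi_i(\tau)$ is a tame function of $(z,a)$, and $\Psi_i(\tau)^*\sigma\nabla_a-\nabla_a$ is negligible. If $\tau\in T_c$, then $\sigma(\Psi_i(\tau))\Psi_i(\tau)=1$.*

*(b) Locally on $U_i^+\cap U_k^+$, for $i\ne k$, there are bounded $G$-valued functions $\hat g_i,\hat g_k$ with*
$$\Psi_i(\tau)=\sigma(\hat g_i)\,e^{-2\mathrm it\operatorname{Im}\Phi_i}\,\tau\,\hat g_i^{-1},\qquad\hat g_k=\hat g_ie^{\eta_{ik}}+\text{negligible}.$$
*Here $\eta_{ik}=O(1/t)$ is $\mathfrak t$-valued and holomorphic in $a$, and $\tau$ is evaluated on the sheet of the frame. Consequently*
$$\Psi_i(\tau_i)^{-1}\Psi_k(\tau_k)=\hat g_i\,(\tau_i^{-1}\epsilon_{ik}\tau_k)\,\hat g_i^{-1}+\text{negligible}.\tag{7}$$

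*Proof.* (a) The element $\sigma(e^{tS})e^{-tS}$ lies in $T_c$. Tameness then follows from (6), and for derivatives from the Airy equation. The frame $Y_i$ is exactly flat for a connection negligibly close to $\nabla_a$, which gives the second claim. The third holds because $\sigma(\tau)=\tau^{-1}$ on $T_c$.

(b) By (5), multiplying $Y_i$ on the right by $\iota(\mathsf r)$ and an element of $\hat W$ brings it to the form $\hat g_ie^{t\Phi_i}$. Both factors are fixed by $\sigma$, and $\iota(\mathsf r)$ commutes with $Z_i$. This gives the first formula. Up to negligible errors, $\hat g_i$ agrees with the truncated amplitude of a WKB frame. So §5.3 gives the second formula, with $\eta_{ik}=t(c_{ik}-\Phi_k+\Phi_i)$. Cauchy's estimates control the derivatives of these holomorphic errors. Formula (7) follows because $e^{-2\mathrm it\operatorname{Im}\Phi_i}\in T_c$. ∎

## 6. From Bohr–Sommerfeld points to real opers

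In the gauge (1), all opers live on one holomorphic $G$-bundle $\mathcal P$. Fix Sobolev norms $\|\cdot\|_k$, with $k$ derivatives in $L^2$, on forms with values in $\operatorname{ad}\mathcal P$. Passing between the gauges (1) and (3) costs only tame factors.

The monodromy of an oper lies in no proper parabolic subgroup and has centralizer $Z(G)$ [BD, *Quantization*, §3.1]. Consequently its conjugation orbit is closed. It also defines a smooth point of the character variety, with tangent space $H^1(X,\operatorname{ad}\rho)$ of dimension $2N$.

**Lemma 6.1.** *There is $C$ such that, for $a\in O_1$, $t\ge2$ and $\nabla=\nabla_a$, all sections $s$ and one-forms $\beta$ satisfy*
$$\|s\|_3\le t^C\|\nabla s\|_2,\qquad\operatorname{dist}_2(\beta,\ker d_\nabla)\le t^C\|d_\nabla\beta\|_1.$$

*Proof.* The oper $q$ defines a linear map $H^0(\operatorname{ad}\mathcal P)\to H^0(\operatorname{ad}\mathcal P\otimes K_X)$. This map is affine in $q$ and injective for every $q$. By the Nullstellensatz its maximal minors generate the unit ideal, so it has a left inverse polynomial in $q$.

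Write $s=s_0+s_1$ with $s_0$ holomorphic and $\|s_1\|_1\le C\|\bar\partial s\|_0$. Applying the left inverse to $\nabla s_0=\nabla s-\nabla s_1$ gives $\|s\|_0\le t^C\|\nabla s\|_0$. The first estimate follows because $\nabla$ has tame coefficients.

The Hodge star, the Hermitian metric and the Killing form identify $d_\nabla^*$ on two-forms with $\nabla$ on sections. So $d_\nabla d_\nabla^*$ has a tame inverse on $L^2$ two-forms. Its principal part is fixed and its other coefficients are tame. By elliptic regularity, the inverse is tame from $L^2_1$ to $L^2_3$. Finally, $\beta-d_\nabla^*(d_\nabla d_\nabla^*)^{-1}d_\nabla\beta$ is closed. ∎

Suppose that $a_*$ lies in a fixed compact subset of $O_1$ and $t\,\Pi_t(a_*)\in\pi\Gamma$. Choose $\tau_i^*\in\mathcal T_{a_*}(U_i)$ with $\tau_i^*=\epsilon_{ik}\tau_k^*$. By (7), the maps $\Psi_i(\tau_i^*)$ agree on overlaps up to negligible errors.

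Take a partition of unity $(\chi_i)$ and solve $\sum\chi_i\log\big(\Psi_*^{-1}\Psi_i(\tau_i^*)\big)=0$ pointwise by the implicit function theorem. This gives a smooth isomorphism $\Psi_*:\mathcal P\to\sigma\mathcal P$ that is negligibly close to $\Psi_i(\tau_i^*)$ on each $U_i$. Define
$$\beta(a,b,s)=(\Psi_*e^s)^*\sigma\nabla_b-\nabla_a,\qquad(a,b,s)\in\mathcal B\times\overline{\mathcal B}\times L^2_3.$$

**Proposition 6.2.** *There is $C_1$, independent of $M$, such that for large $t$ the map $\beta$ has exactly one zero within distance $t^{-C_1}$ of $(a_*,a_*,0)$. This zero is negligibly close to $(a_*,a_*,0)$. It satisfies $a=b$, and $t\cdot a$ is a good real oper.*

*Proof.* The map $\beta$ is holomorphic with values in $L^2_2$. It is tame on the unit ball about $(a_*,a_*,0)$ and negligible at the centre. Put $\nabla=\nabla_{a_*}$, and let $\operatorname{pr}$ be the orthogonal projection of $L^2_2$ onto $\ker d_\nabla$. Flatness gives
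$$d_\nabla\beta=-[\nabla_a-\nabla,\beta]-\tfrac12[\beta,\beta].\tag{8}$$

*The linearization.* Write $\dot\kappa(\dot a)=\sum\dot a_ke_k\,dz$. Up to a negligible operator of order zero, the derivative of $\beta$ at the centre is
$$L(\dot a,\dot b,\dot s)=\nabla\dot s+t\,\dot\kappa(\dot a)-t\operatorname{Ad}\Psi_*^{-1}\big(\sigma\dot\kappa(\dot b)\big).$$
Over a regular disc, take the $\mathfrak t$-component of $\operatorname{Ad}g_i^{-1}(\cdot)$ and extend it equivariantly to the other sheets. By Lemma 5.2(b), these projections agree on overlaps up to negligible errors. Patch them to a map $\varpi$ from sections of $\operatorname{ad}\mathcal P$ to $\mathfrak t$-valued functions on $p^{-1}(X')$.

Up to negligible operators, $\varpi\nabla=d\varpi$ and $\varpi(\operatorname{Ad}\Psi_*^{-1}\sigma x)=\overline{\varpi x}$. Differentiating $\operatorname{Ad}g_0^{-1}\kappa(a)dz=\lambda_a$ in $a$ gives $\varpi\dot\kappa(\dot a)=\dot\lambda(\dot a)+O(|\dot a|/t)$. Hence, over any fixed cycle in $p^{-1}(X')$,
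$$\oint\varpi L=t\oint\big(\dot\lambda(\dot a)-\overline{\dot\lambda(\dot b)}\big)+O(|\dot a|+|\dot b|)+O(t^{C-M}\|\dot s\|_3).$$
By Lemma 4.1(c) and the Hodge decomposition, the periods on the right determine $(\dot a,\dot b)$. Thus
$$|\dot a|+|\dot b|\le t^C\|L(\dot a,\dot b,\dot s)\|_2+O(t^{C-M}\|\dot s\|_3).$$
Lemma 6.1 bounds $\|\dot s\|_3$ by $t^C(\|L(\dot a,\dot b,\dot s)\|_2+|\dot a|+|\dot b|)$. For large $M$, it follows that the derivative of $\beta$ is bounded below by $t^{-C}$.

Differentiating (8) and using Lemma 6.1 shows that composing this derivative with $\operatorname{pr}$ changes it negligibly. The composite is Fredholm of index $2N-\dim H^1(X,\operatorname{ad}\rho)=0$ as a map to $\ker d_\nabla$. It therefore has a tame inverse.

*Solving the equation.* By Cauchy's estimates, the second derivative of $\operatorname{pr}\beta$ is tame. The contraction principle gives a unique zero of $\operatorname{pr}\beta$ in a ball of radius $t^{-C_1}$. This zero is negligibly close to the centre, and the derivative there is invertible. At this zero, Lemma 6.1 and (8) give
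$$\|\beta\|_2\le t^C\big(|a-a_*|+\|\beta\|_2\big)\|\beta\|_2.$$
The bracket is negligible, so $\beta=0$. Injectivity of the derivative says that no nonzero pair $(\dot a,\dot b)$ gives equal classes in $H^1(X,\operatorname{ad}\rho)$. So the multiplicity is one.

*Reality.* Put $\Psi=\Psi_*e^s$. Then $\sigma(\Psi)^{-1}$ is an isomorphism $\nabla_b\to\sigma\nabla_a$, and it is negligibly close to $\Psi_*$ by Lemma 5.2(a). Uniqueness gives $a=b$ and $\sigma(\Psi)\Psi=1$.

*The real form.* At a point $x$ of a regular disc, $\Psi(x)$ is negligibly close to $\sigma(g_i)\tau g_i^{-1}$ for some $\tau\in T_c$. This equals $\sigma(k)k^{-1}$ for the bounded element $k=g_i\tau^{-1/2}$. Write $\Psi(x)=\sigma(k)e^yk^{-1}$ with $y$ small. The relation $\sigma(\Psi)\Psi=1$ gives $\sigma y=-y$. Thus $\Psi(x)=\sigma(k_1)k_1^{-1}$ with $k_1=ke^{-y/2}$. The monodromy $\rho$ at $x$ satisfies $\Psi(x)\rho\Psi(x)^{-1}=\sigma\rho$, so $k_1^{-1}\rho k_1$ takes values in $G(\mathbb R)$. ∎

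## 7. There are no other solutions

**Proposition 7.1.** *Let $O\Subset O_1$. For large $t$, every pair $(a,b)$ with $a\in O$ and $(t\cdot a,t\cdot b)\in\mathcal Z$ arises from Proposition 6.2.*

*Proof.* It suffices to take a sequence of such pairs with $t\to\infty$ and prove the claim along a subsequence. We pass to subsequences freely, and use supremum norms. By (4) and Proposition 2.4, we may assume that $a$ and $b$ have the same limit. Since the monodromies have closed orbits, there is an isomorphism $\Psi:\nabla_a\to\sigma\nabla_b$.

**Step 1: $a-b$ is negligible.** Indicate the parameter by a superscript, and put
$$s_i=(g_i^b)^{-1}\,\Psi_i^b(1)^{-1}\,\Psi\,g_i^a:U_i^+\to G.$$
Let $s_i$ act on $\mathfrak g$, and put $m=\max_i\sup_{U_i}|s_i|\ge1$. On overlaps, $s_i$ and $s_k$ differ by bounded left and right factors in $G$. So $|s_i|=O(m)$ on $U_i^+$, and
$$ds_i=t(\omega_i^bs_i-s_i\omega_i^a)+m\cdot\text{negligible}.\tag{9}$$
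In particular, $\bar\partial(s_i/m)\to0$ uniformly. Subtracting a Cauchy transform and applying Montel's theorem, we may assume that $s_i/m$ converges locally uniformly to a holomorphic map $s_i^\infty$. One of these limits is nonzero. The overlap relations and connectedness of $X$ show that none vanishes identically.

Fix a regular disc meeting $X'$. Dividing (9) by $tm$ shows that $s_i^\infty$ commutes with $\operatorname{ad}\lambda$. By Lemma 4.1(a), it preserves $\mathfrak t$ and each root line. If $m$ is bounded, then $s_i^\infty$ is invertible. If $m\to\infty$, every homogeneous invariant polynomial of positive degree vanishes on its image. That image then consists of nilpotent elements, so $s_i^\infty|_{\mathfrak t}=0$. In either case $s_i^\infty$ is nonzero on the line of some root $\nu$.

Over a regular disc, on the sheet of the frame $g_in$ with $n\in\hat W$, let $\phi_i$ be the $(\nu,\nu)$-entry of $n^{-1}s_in/m$. By (9) and Lemma 5.2(b),
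$$d\phi_i=t\,\nu(\lambda_b-\lambda_a)\,\phi_i+\text{negligible},\qquad|\phi_k|=|\phi_i|\big(1+O(|a-b|/t)\big)+\text{negligible}.\tag{10}$$
The second relation uses $\epsilon_{ik}\in T_c$. We also have $\lambda_b-\lambda_a=\dot\lambda(b-a)+o(|b-a|)$ over the regular discs.

Suppose that $t|b-a|\to\infty$. Dividing the first relation in (10) by $t|b-a|$ gives, in the limit, $\nu(\dot\lambda(\dot a))\,\phi_i^\infty=0$ for some $\dot a\ne0$. This contradicts Lemma 4.1. So $t|b-a|$ is bounded.

By (10), Gronwall's inequality and connectedness, the $|\phi_i|$ are now bounded below on all of $p^{-1}(X')$. Changing the sheet by $s_\nu$ replaces $\nu$ by $-\nu$. Hence the image of $s_i^\infty$ contains the root lines of both $\pm\nu$, and so contains a nonzero semisimple element. Therefore $m$ is bounded.

Finally, integrate $d\log|\phi_i|$ around cycles in $p^{-1}(X')$. By (10),
$$t\operatorname{Re}\oint\nu(\lambda_b-\lambda_a)=O(|a-b|/t)+\text{negligible}.$$
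A nonzero holomorphic form on $\tilde X_a$ has a period with nonzero real part. So Lemma 4.1 shows that $a-b$ is negligible.

**Step 2: $\Psi$ is locally standard.** Replace $b$ by $a$ in the definition of $s_i$. Then $s_i$ is bounded and $ds_i=t[\omega_i,s_i]+\text{negligible}$. Decompose $\operatorname{End}\mathfrak g$ into irreducible $\mathfrak l_i$-modules. The components of $s_i$ in trivial modules are constant up to negligible errors. We claim that the component $w$ in a nontrivial module is negligible on $U_i$.

After subtracting a Cauchy transform, we may assume that $w$ is holomorphic. Then $w'=tAw+\text{negligible}$, where $A\,dz$ is the action of $\omega_i$. It suffices to prove, for concentric discs $U_i\subset V\Subset V'\subset U_i^+$, that
$$\sup_V|w|=O(\varepsilon),\qquad\text{where }\varepsilon=t^{-1}\sup_{V'}|w|+\text{negligible}.\tag{11}$$
Iterating (11) $M$ times then proves the claim. Cauchy's estimate gives $Aw=O(\varepsilon)$ on any intermediate disc.

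If the module has no zero weight, the limit of $\det A$ is not identically zero, by Lemma 4.1(a). Invert $A$ on an intermediate circle that avoids the zeros of this limit. The maximum principle gives (11).

Otherwise the disc is turning, and the module is $\operatorname{Sym}^{2\ell}\mathbb C^2$ with $\ell\ge1$ and trivial action of the centre of $\mathfrak l_i$. Use $\zeta$ as the coordinate. At every point, the kernel of $A=n_-+\zeta n_+$ is spanned by $v=(v_-^2-\zeta v_+^2)^\ell$. Hence $w=\phi v+O(\varepsilon)$, where $\phi$ is the coefficient of $v_-^{2\ell}$ in $w$.

For the invariant symmetric form, $\langle v,Aw\rangle=0$ and $\langle v,v\rangle=c\,\zeta^\ell$ with $c\neq0$. Pair the differential equation with $v$, and use Cauchy's estimate for $w-\phi v$. This gives
$$\zeta^{\ell-1}\big(\zeta\phi'+\tfrac\ell2\phi\big)=O(\varepsilon).$$
The maximum principle removes the factor $\zeta^{\ell-1}$. Integrating $(\zeta^{\ell/2}\phi)'$ from $\zeta=0$ then gives $\phi=O(\varepsilon)$, which proves (11).

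Thus, up to negligible errors on $U_i$, the map $\operatorname{Ad}s_i$ is constant and commutes with $\operatorname{ad}\mathfrak l_i$. Since $s_i$ is bounded, it is negligibly close to a constant $\tau_i\in Z_i$. In other words, $\Psi=\Psi_i(\tau_i)+\text{negligible}$ on $U_i$.

**Step 3: the quantization condition.** By (7), $\tau_i^{-1}\epsilon_{ik}\tau_k=1+\text{negligible}$. Use the decomposition $T=T_c\times\exp\mathfrak t_{\mathbb R}$. The logarithms of the noncompact parts of the $\tau_i$ form a $0$-cochain of $\mathfrak t_a$ with negligible coboundary. They are negligible, since $H^0(X,\mathfrak t_a)=0$. So we may take $\tau_i\in\mathcal T_a(U_i)$.

The class of $\epsilon$ in $H/\Gamma$ is therefore negligible. Since $\Pi_t$ is a diffeomorphism with uniform bounds, there is $a_*$ negligibly close to $a$ with $t\,\Pi_t(a_*)\in\pi\Gamma$. The cochain $(\tau_i/\tau_i^*)$ has negligible coboundary. By Lemma 4.1(b), it is negligibly close to an element of $Z(G)$.

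After multiplying $\Psi$ by a central element, we have $\Psi=\Psi_*e^s$ with $s$ negligible in the supremum norm. The gauge transformation $e^s$ relates the tame connections $\nabla_a$ and $\Psi_*^*\sigma\nabla_b$, whose difference is negligible in $C^3$. Differentiating this relation shows that $s$ is negligible in $C^3$. So $(a,b,s)$ is the zero found in Proposition 6.2. ∎

## 8. Proof of Theorem B

Fix $M$ large enough for §§6–7, and a neighbourhood $O\Subset O_1$ of $a_0$. By Proposition 6.2, each solution $a_*$ of $t\,\Pi_t(a_*)\in\pi\Gamma$ near $\overline O$ yields one good real oper $t\cdot a$, with $a-a_*$ negligible. By Proposition 7.1, these account for all points of $\mathcal Z$ over $t\cdot O$. Since $\Pi_t=\Pi+O(t^{-2})$, part (2) follows with $\gamma(a)=t\,\Pi_t(a_*)$.

Identify $\mathcal B$ with the diagonal in $\mathcal B\times\overline{\mathcal B}$, and let $\mu$ be a weak limit of the measures $\mu_t$ from §3.2. Part (2) and lattice point counting give $\mu=\pi^{-2N}\operatorname{vol}$ on $\mathcal B^\circ$. The rest of the diagonal lies in the proper algebraic subset $(\mathcal B\setminus\mathcal B^\circ)\times\overline{\mathcal B}$, which is pluripolar. By Proposition 3.1, it has $\mu$-measure zero.

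Hence $\operatorname{vol}$ is locally finite on $\mathcal B$, and $\mu_t\to\pi^{-2N}\operatorname{vol}$. The measures counting real opers, or good real opers, are dominated by $\mu_t$. They agree with $\mu_t$ over compact subsets of $\mathcal B^\circ$ for large $t$, so they have the same limit. Part (1) now follows from (4) and $\operatorname{vol}(\partial\Omega)=0$. ∎
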